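\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}\ }
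\newcommand{\epf}{\hfill$\Box$\medskip}

\title{The rate of convergence of the Markov chain approximation method for controlled reflected diffusions and mean field games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that every Markov chain approximation with mesh $h$ that is locally consistent to first order converges at rate $h^{1/2}$, up to a logarithmic factor. The volatility may be controlled and degenerate, the data are only Lipschitz, and reflecting barriers and path dependence are allowed. The exponent $1/2$ is optimal. It replaces the exponent $1/5$ of Barles and Jakobsen for general chains in the Markovian case without reflection. The estimate holds not only for value functions but for the whole set of controlled laws on path space. As a consequence we obtain error bounds, on any time horizon, for Markov chain approximations of mean field games (MFGs).

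\medskip\noindent{\bf AMS Classification:} 65M15, 93E20, 60F17, 91A16, 60K25.

\medskip\noindent{\bf Keywords:} Markov chain approximation method, rate of convergence, degenerate Bellman equations, mean field games, reflected diffusions, coupling.
\end{abstract}

\section{Introduction}\label{sec1}

Mean field games (MFGs) were introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e, and Caines \cite{HMC} as limits of games with many weakly interacting players. A solution is a law on path space which, when frozen in the coefficients, is reproduced by an optimally controlled diffusion. Explicit solutions are rare, so the control problem has to be discretized.

The most flexible discretization is Kushner's Markov chain approximation method \cite{KD}. It asks only for \emph{local consistency}: the steps of the chain are small, and their mean and covariance are close to those of the diffusion. Bayraktar, Budhiraja, and Cohen \cite{BBC} applied it to an MFG with reflecting barriers that arises from queues in heavy traffic \cite{BBC2}. They proved convergence for a short horizon, a constant volatility, and a Hamiltonian with a Lipschitz minimizer. Their proof, like the general theory in \cite{KD}, identifies weak limits and gives no error bound. This raises a basic question, which is already open for a single controller. How accurate is a chain about which nothing is known except local consistency?

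The question has a long history for Markovian problems without reflection. Let $h$ be the spatial mesh, with a time step of order $h^2$. Krylov \cite{K00} obtained the first rates for degenerate Bellman equations with variable coefficients by his method of shaking the coefficients. For general monotone schemes, including the chains of Kushner and Dupuis \cite{KD} and of Bonnans and Zidani \cite{BZ}, Barles and Jakobsen \cite{BJ} bounded the error by $h^{1/2}$ on one side and by $h^{1/5}$ on the other; see also \cite{JPR}. These bounds use that the third moments of the steps nearly vanish. The two-sided rate $h^{1/2}$ is known for schemes with additional structure. Examples are sums of second differences whose weights have Lipschitz square roots \cite{K05,DK} and semi-Lagrangian schemes \cite{DJ}. For path dependent problems, Dolinsky \cite{Dol} and Tan \cite{Tan} obtained rates of essentially $h^{1/4}$ for particular schemes. We know of no general rate for degenerate problems with reflection. For MFGs, rates have been proved for uncontrolled volatility under regularity assumptions on the Hamiltonian or the master equation \cite{CCD,BC,BLP,MO}. Convergence for nondifferentiable Hamiltonians is proved in \cite{OS}.

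We answer the question up to a logarithm. Suppose that the steps are $O(h)$ and that the drift and covariance of the chain are correct up to $O(h)$. Our main result, Theorem \ref{thm:main}, says that every controlled diffusion can be coupled with a controlled chain, and every controlled chain with a controlled diffusion, so that
\[
\Big(\E\sup_{t\le T}|X(t)-X^h(t)|^2\Big)^{1/2}\le C\,h^{1/2}\log^2(1/h).
\]
No regularity of the transition probabilities is needed, and nothing is assumed about third moments. The same bound follows for value functions. It also follows that the approximate solutions of an MFG and of its discretization are the same, up to this error, on any horizon. The exponent $1/2$ cannot be improved.

The proof is probabilistic. The obstacle is that a control may switch much faster than the chain can follow. We displace the process to be imitated by an independent offset of size $h^{1/2}$, and the chain draws its control from the conditional law given the displaced position. The resulting covariance is smooth \emph{relative to itself}, however degenerate it is. For such covariances we prove an invariance principle in the quadratic Wasserstein distance, with an error of about $h$ on a time block of length about $h$. At the end of each block the imitated path is resampled in a way that restores the independence of the offset. The offsets then telescope, and the errors of the blocks are nearly martingale differences. Thus about $1/h$ errors of size $h$ add up to $h^{1/2}$.

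Several ingredients have precedents. Conditioning on the position is the Markovian projection of Gy\"ongy \cite{Gy}; see also \cite{BS}. Smoothing before projecting is used for the superposition principle \cite{Tre}, and may be seen as dual to Krylov's shaking. The invariance principle uses Lindeberg's replacement method, as in Bolthausen \cite{Bol} for martingales and Zhai \cite{Zhai} for the Wasserstein distance, together with Bernstein's method for derivative estimates.

We study the discretization error only. We do not show that the fixed point iteration of \cite{BBC} converges on long horizons. Our bounds apply to an approximate solution of the discrete game however it was computed; algorithms for monotone games can be found in \cite{HS,BEVZ}.

Section \ref{sec2} describes the control problem and the MFG. Section \ref{sec3} introduces the chains and the coupling and gives the main results. The auxiliary results are proved in Section \ref{sec4}. Section \ref{sec5} contains two examples showing that the exponents are optimal.

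\subsection{Preliminaries}

Let $\cC=\cC([0,T]:\R^d)$. For $x\in\cC$ put $\|x\|_t=\sup_{[0,t]}|x|$ and $x^t=x(\cdot\wedge t)$. We write $\cP(S)$ for the probability measures on $S$, $\cL(X)$ for the law of $X$, and $W_p$ for the Wasserstein distance of order $p$. On $\cP(\cC)$ it is taken with respect to $\|\cdot\|_T$. Given a filtration $\{\cF_j\}$, $\E_j$ denotes conditional expectation given $\cF_j$.

For matrices, $|A|$ is the operator norm, $A:B=\tr(A^\top B)$, and inequalities are in the sense of quadratic forms. For $A,B\ge0$,
\begin{equation}\label{eq:sqrt}
|A^{1/2}-B^{1/2}|\le|A-B|^{1/2}.
\end{equation}
For linear maps $A,B$ from $\R^d$ to a Hilbert space, the Araki--Yamagami inequality \cite{AY} states that, in the Hilbert--Schmidt norm,
\begin{equation}\label{eq:AY}
\|(A^*A)^{1/2}-(B^*B)^{1/2}\|_{HS}\le\sqrt2\,\|A-B\|_{HS}.
\end{equation}
Let $\rho$ be the probability density on $\R^d$ proportional to $\exp(-\sqrt{1+|z|^2})$. It satisfies
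\begin{equation}\label{eq:rho}
e^{-|y|}\rho(z)\le\rho(z+y)\le e^{|y|}\rho(z),\qquad|\partial^\gamma\rho|\le C_\gamma\,\rho\quad\text{for every multi-index }\gamma.
\end{equation}
The next inequality is due to Peyre \cite{Pey}. We recall the short argument from \cite{Led}.

\begin{lemma}\label{lem:peyre}
Let $\mu,\mu'\in\cP(\R^d)$ have densities and finite second moments. If $|\mu(\psi)-\mu'(\psi)|\le c\,\mu(|D\psi|^2)^{1/2}$ for all $\psi\in\cC_b^\infty(\R^d)$, then $W_2(\mu,\mu')\le2c$.
\end{lemma}

\pf{Proof} By mollification the hypothesis extends to bounded Lipschitz $\psi$. The function $\psi_s(z)=\inf_y\{\psi(y)+|z-y|^2/(2s)\}$ satisfies $\partial_s\psi_s=-\frac12|D\psi_s|^2$ a.e. Put $\mu_s=\mu'+(1-s)^2(\mu-\mu')$ and $G_s=\mu(|D\psi_s|^2)^{1/2}$. Then
\[
\tfrac{d}{ds}\mu_s(\psi_s)\le-\tfrac12(1-s)^2G_s^2+2c(1-s)G_s\le2c^2.
\]
Hence $\mu'(\psi_1)-\mu(\psi)\le2c^2$, and Kantorovich duality gives $\frac12W_2^2(\mu,\mu')\le2c^2$.\epf

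\section{The control problem and the MFG}\label{sec2}

\subsection{Description of the control problem}

Fix $T>0$, $x_0\in\R^d$, and a compact metric space $U$. The coefficients $b,\sigma,f$ are continuous functions on $[0,T]\times\cC\times U$ with values in $\R^d$, $\R^{d\times d}$, and $\R$, respectively, and $g:\cC\to\R$. The following is in force throughout.

\begin{assumption}\label{ass}
There is $K\ge1$ such that $b,\sigma,f$ are bounded by $K$, $g$ is $K$-Lipschitz, and for $\phi=b,\sigma,f$,
\[
|\phi(t,x,u)-\phi(s,y,u)|\le K\big(|t-s|^{1/2}+\|x^t-y^s\|_T\big).
\]
\end{assumption}

Unless stated otherwise, $C$ denotes a constant that depends only on $d,K,T$ and may change from line to line.

A \emph{controlled diffusion} consists of a filtered probability space with a Brownian motion $B$, a progressively measurable $U$-valued process $u$, and the solution of
\begin{equation}\label{eq:sde}
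X(t)=x_0+\int_0^tb(s,X,u(s))\,ds+\int_0^t\sigma(s,X,u(s))\,dB(s).
\end{equation}
Let $\cA\subset\cP(\cC)$ be the set of all laws of such $X$. The cost and the value are
\[
J=\E\Big[\int_0^Tf(t,X,u(t))\,dt+g(X)\Big],\qquad V=\inf J.
\]
Replacing $\sigma$ by $(\sigma\sigma^\top)^{1/2}$ changes neither $\cA$ nor $V$, and by \eqref{eq:AY} it preserves Assumption \ref{ass} with a larger $K$. We therefore take $\sigma$ symmetric and nonnegative. For $m\in\cP(U)$ set
\[
b(t,x,m)=\int b(t,x,u)\,m(du),\qquad\sigma(t,x,m)=\Big(\int\sigma(t,x,u)^2\,m(du)\Big)^{1/2}.
\]
By \eqref{eq:AY}, applied to maps into $L^2(m;\R^d)$, these functions satisfy the Lipschitz bound of Assumption \ref{ass} with constant $C$, uniformly in $m$.

\subsection{Description of the MFG}

Let $\cM\subset\cP(\cC)$ be a set of laws with finite first moment. For each $\nu\in\cM$ we are given data $(b_\nu,\sigma_\nu,f_\nu,g_\nu)$ that satisfy Assumption \ref{ass} with the same $K$. Denote the corresponding cost and value by $J_\nu$ and $V_\nu$.

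\begin{definition}\label{def:mfg}
Let $\eps\ge0$. A law $\nu\in\cM$ is an {\bf $\eps$-solution of the MFG} if there is a controlled diffusion for $(b_\nu,\sigma_\nu)$ with $W_1(\cL(X),\nu)\le\eps$ and $J_\nu\le V_\nu+\eps$. A {\bf solution} is a $0$-solution.
\end{definition}

\subsection{Reflecting barriers and queues}\label{sec23}

Reflection is a special case of path dependence. Let $\Gamma=(\Gamma_1,\Gamma_2)$ be a Skorohod map, where $\Gamma_1(x)$ is the constrained path and $\Gamma_2(x)$ collects the reflection terms. Suppose that $\Gamma$ is Lipschitz for $\|\cdot\|_T$. This holds for an interval \cite{KLRS}, hence for a box with normal reflection, and for the oblique reflections of open queueing networks \cite{HR,DI}.

We regard $X$ in \eqref{eq:sde} as the unconstrained process and $\Gamma_1(X)$ as the state. Since $\Gamma_1(x)(t)=\Gamma_1(x^t)(T)$, bounded Lipschitz functions of time and the current state satisfy Assumption \ref{ass}. A cost $\int_0^Ty(t)\cdot d\Gamma_2(x)(t)$ for idleness or rejections, with $y$ Lipschitz, is Lipschitz in $x$ by integration by parts. It can therefore be included in $g$.

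Suppose that the coefficients also depend on the law $\nu(t)$ of $\Gamma_1(x)(t)$ under $\nu$, in a $W_1$-Lipschitz way. Take for $\cM$ the laws of paths starting at $x_0$ with $\int\|x^t-x^s\|_T\,d\nu\le K_1|t-s|^{1/2}$. For $K_1$ large this set contains the laws of all the controlled diffusions and chains considered here, and Assumption \ref{ass} holds uniformly on it. In particular the MFG treated in \cite[Section 3]{BBC} is covered, without the conditions imposed there on the minimizer of the Hamiltonian.

\section{The numerical scheme and its error}\label{sec3}

\subsection{Approximating controlled Markov chains}

Fix a mesh $h\in(0,e^{-2}]$, a time step $\Delta=T/N\le h^2$, and a tolerance $\theta\in[0,K]$. Put
\[
t_j=j\Delta,\qquad\ell=\log(1/h),\qquad\eta=h^{1/2}.
\]
A sequence $X_0=x_0,X_1,\dots,X_N$ is identified with its linear interpolation on the grid $\{t_j\}$, and $\xi_j=X_{j+1}-X_j$ are its steps. For the law $q$ of a random vector $\xi$ define
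\[
\mathsf b[q]=\Delta^{-1}\E\xi,\qquad\mathsf s[q]=\big(\Delta^{-1}\operatorname{Cov}\xi\big)^{1/2}.
\]

\begin{definition}\label{def:scheme}
A {\bf locally consistent scheme} is a family of laws $q=q_j(x,u)\in\cP(\R^d)$, $j<N$, depending measurably on $(x_0,\dots,x_j)$ and $u\in U$, such that
\begin{equation}\label{eq:lc}
q(|\xi|\le Kh)=1,\qquad|\mathsf b[q]-b(t_j,x,u)|+|\mathsf s[q]-\sigma(t_j,x,u)|\le\theta.
\end{equation}
A {\bf controlled chain} for the scheme is a sequence $(X_j,u_j)$, adapted to some filtration $\{\cF_j\}$, such that the conditional law of $\xi_j$ given $\cF_j$ is $q_j(X,u_j)$.
\end{definition}

The scheme need only be defined on paths that the chain can reach. Let $\cA^h\subset\cP(\cC)$ be the set of laws of controlled chains, and put
\[
J^h=\E\Big[\Delta\sum_{j<N}f(t_j,X,u_j)+g(X)\Big],\qquad V^h=\inf J^h.
\]
Controls may be randomized. As usual, this does not change the value given by dynamic programming.

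\begin{remark}\label{rem:theta}
The condition $\Delta\le h^2$ is a normalization, since $h$ may be multiplied by a constant. By \eqref{eq:sqrt}, the usual conditions
\[
\E_j\xi_j=\Delta\,(b+O(h)),\qquad\operatorname{Cov}_j\xi_j=\Delta\,(\sigma^2+O(h))
\]
give $\theta=O(h^{1/2})$. This covers the explicit schemes of \cite{KD,BZ}. The chain of \cite{BBC} is the image under $\Gamma$ of the sum of its rate control steps, and these steps satisfy \eqref{eq:lc}.
\end{remark}

A diffusion observed on the grid mixes several controls within one step. We therefore need a larger class of processes. A \emph{relaxed chain} is an adapted sequence $(X_j,m_j)$, with $m_j\in\cP(U)$, such that the conditional law of $\xi_j$ given $\cF_j$ satisfies \eqref{eq:lc} with $(X,m_j)$ in place of $(x,u)$. We will show that any scheme can imitate any relaxed chain.

\medskip\noindent{\bf Two auxiliary results.} The first one adjusts the mean and covariance of a step while keeping it bounded.

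\begin{lemma}\label{lem:corr}
Let $\xi$ have law $q$, with $|\xi|\le Kh$ and $|\mathsf b[q]|\le2K$. Let $\beta\in\R^d$ and the symmetric matrix $\varsigma\ge0$ have norm at most $K$. There is a measurable function $\chi$ of $(\xi,q,\beta,\varsigma)$ and of independent random signs, with mean $\Delta\beta$ and covariance $\Delta\varsigma^2$, such that
\[
|\chi|\le Ch,\qquad\tr\operatorname{Cov}(\chi-\xi)\le C\Delta\,|\varsigma-\mathsf s[q]|^2.
\]
\end{lemma}

We call $\chi$ the \emph{correction of $\xi$ to $(\beta,\varsigma)$}. The second result is the invariance principle. Its constant does not depend on the smallest eigenvalue of $A_j$ or on how $A_j$ varies with $j$.

\begin{proposition}\label{prop:inv}
Let $c\ge1$, $0<\tau\le\eta^2$, and $n\tau\le1/\ell$. For $j<n$ let $A_j\le cI$ be a positive definite matrix, and let $a_j$ be a symmetric matrix valued function on $\R^d$, with bounded derivatives of all orders, such that
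\begin{equation}\label{eq:rel}
a_j(z)\ge c^{-1}A_j,\qquad-cA_j\le\partial^\gamma a_j(z)\le cA_j\quad\text{for }0\le|\gamma|\le3.
\end{equation}
Let $Z$ be an adapted sequence, with deterministic $Z_0$, whose steps $\zeta_j=Z_{j+1}-Z_j$ satisfy
\begin{equation}\label{eq:walk}
|\zeta_j|\le c\eta,\qquad|\E_j\zeta_j|\le c\eta\tau,\qquad|\E_j[\zeta_j\zeta_j^\top]-\tau a_j(Z_j)|\le c\eta^2\tau.
\end{equation}
If $Z'$ is another such sequence with $Z_0'=Z_0$, then $W_2(\cL(Z_j),\cL(Z'_j))\le C\eta\ell$ for all $j\le n$, where $C$ depends only on $c$ and $d$.
\end{proposition}

Both results are proved in Section \ref{sec4}.

\medskip\noindent{\bf The coupling.} Fix a relaxed chain $(X,m)$ and a scheme $q$. Let $n=\lfloor h/(\ell\Delta)\rfloor\ge1$ and $\delta=n\Delta$, so that $h/(2\ell)\le\delta\le h/\ell$. Put $j_k=kn\wedge N$. Block $k$ consists of the indices $j_k\le j<j_{k+1}$. There are at most $C\ell/h$ blocks. On block $k$ we freeze the coefficients:
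\[
\beta_k(\cdot)=b(t_{j_k},X,\cdot),\qquad\varsigma_k(\cdot)=\sigma(t_{j_k},X,\cdot).
\]
For $j$ in block $k$, let $\chi_j$ be the correction of $\xi_j$ to $(\beta_k(m_j),\varsigma_k(m_j))$, performed conditionally on $\cF_j$. The signs used for it are adjoined to $\cF_{j+1}$.

The \emph{record} of a block is the list $\omega$ of its triples $(m_j,\xi_j,\chi_j)$. Let $H_k$ be the list of the records of the blocks before $k$. It determines $\beta_k$ and $\varsigma_k$. Let $\PP_H$ be the conditional law of the record of block $k$ given $H_k=H$, and let $\E_H$ be the corresponding expectation. For $j_k\le j\le j_{k+1}$ and $z\in\R^d$ define
\[
S_j(\omega)=\frac1\eta\sum_{i=j_k}^{j-1}\chi_i(\omega),\qquad w_j(z,\omega)=\frac{\rho(z-S_j(\omega))}{\E_H\,\rho(z-S_j)},\qquad\pi_j(z,d\omega)=w_j(z,\omega)\,\PP_H(d\omega).
\]
Thus $\pi_j(z,\cdot)$ is the conditional law of the record, given that $S_j$ plus an independent offset with density $\rho$ equals $z$. The \emph{reference walk} on block $k$ is the Markov chain $Z$ that at step $j$ draws a fresh record $\omega$ from $\pi_j(Z_j,\cdot)$ and moves by $\chi_j(\omega)/\eta$. Denote by $Q_H(z,\cdot)$ the law of $Z_{j_{k+1}}$ when $Z_{j_k}=z$.

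We now build a controlled chain $X'$ and a copy of the records on a new probability space. Every draw below uses new independent randomness.

\begin{construction}\label{con}
Let $X'_0=x_0$, let $H_0$ be empty, and draw $z_0$ with density $\rho$. Suppose that $H_k$, $z_k$, and $X'_0,\dots,X'_{j_k}$ have been defined. Let $\cG_k$ be generated by all the draws made so far, and put $H=H_k$ and $Z'_{j_k}=z_k$.
\begin{itemize}
\item For $j=j_k,\dots,j_{k+1}-1$, draw a record $\omega$ from $\pi_j(Z'_j,\cdot)$, then $u_j$ from $m_j(\omega)$, and then $\xi'_j$ from $q_j(X',u_j)$. Let $\chi'_j$ be the correction of $\xi'_j$ to $(\beta_k(u_j),\varsigma_k(u_j))$. Set
\[
X'_{j+1}=X'_j+\xi'_j,\qquad Z'_{j+1}=Z'_j+\chi'_j/\eta.
\]
Denote the final position of $Z'$ in this block by $y'_k$.
\item Draw $y_k$, given $\cG_k$ and $y'_k$, so that conditionally on $\cG_k$ the pair $(y'_k,y_k)$ is a $W_2$-optimal coupling of $\cL(y'_k\mid\cG_k)$ and $Q_H(z_k,\cdot)$.
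\item Draw a record $\omega$ from $\pi_{j_{k+1}}(y_k,\cdot)$. Append it to $H_k$ to form $H_{k+1}$, and set $z_{k+1}=y_k-S_{j_{k+1}}(\omega)$.
\end{itemize}
\end{construction}

Optimal couplings can be selected measurably \cite[Corollary 5.22]{Vil}. The records drawn in the first item serve only to choose $u_j$. On the new space, $X$ and $\chi_j$ refer to the records appended in the last item.

\begin{proposition}\label{prop:imit}
In Construction \ref{con}, $X'$ is a controlled chain for $q$, $X$ has the law of the given relaxed chain, and
\[
\E\|X-X'\|_T^2\le C\,(\theta^2+h\ell^3).
\]
\end{proposition}

The proof is in Section \ref{sec4}.

\subsection{Approximating the controlled diffusion}

We can now state the main result. Put
\[
r_h=\theta+h^{1/2}\log^2(1/h).
\]

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass} holds. There is a constant $C$, depending only on $d,K,T$, such that for every locally consistent scheme
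\[
\sup_{\mu\in\cA}\ \inf_{\mu'\in\cA^h}W_2(\mu,\mu')+\sup_{\mu'\in\cA^h}\ \inf_{\mu\in\cA}W_2(\mu,\mu')\le C\,r_h.
\]
\end{theorem}

\pf{Proof} Under all the laws involved, $\E\|X-x_0\|_T^2\le C$. We may therefore assume that $h$ is so small that $h'=h\ell\le e^{-2}$.

\emph{Step 1: a truncated Euler scheme.} Given a controlled diffusion $(X,u)$, define $\bar X_0=x_0$ and
\begin{gather*}
\bar X_{j+1}=\bar X_j+\Xi_j1_{\{|\Xi_j|\le h'\}},\\
\Xi_j=\int_{t_j}^{t_{j+1}}b(t_j,\bar X,u(s))\,ds+\int_{t_j}^{t_{j+1}}\sigma(t_j,\bar X,u(s))\,dB(s).
\end{gather*}
Here $\E_j$ denotes conditioning at time $t_j$. The vector $\Xi_j/\sqrt\Delta$ is conditionally sub-Gaussian. With $\lambda=h^2/\Delta\ge1$ we have $h'^2/\Delta=\lambda\ell^2\ge(\lambda+\ell^2)/2$, and hence
\begin{equation}\label{eq:trunc}
\E_j\big[|\Xi_j|^21_{\{|\Xi_j|>h'\}}\big]\le C\Delta e^{-(\lambda+\ell^2)/C}\le C\Delta^4.
\end{equation}
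Let $m_j=\E_j[\Delta^{-1}\int_{t_j}^{t_{j+1}}\delta_{u(s)}\,ds]$. Then $\Xi_j$ has conditional mean $\Delta b(t_j,\bar X,m_j)$ and conditional covariance $\Delta\sigma(t_j,\bar X,m_j)^2+O(\Delta^{3/2})$. By \eqref{eq:trunc} and \eqref{eq:sqrt}, $(\bar X,m)$ is a relaxed chain with mesh $h'$ and tolerance $Ch^{1/2}$.

Let $\varpi$ be the largest oscillation of $X$ over a grid interval. Then $\E\varpi^2\le(CN\Delta^2)^{1/2}\le Ch$. On $[t_j,t_{j+1}]$ the integrands in \eqref{eq:sde} and in $\Xi_j$ differ by at most $C(\sqrt\Delta+\varpi+\max_{i\le j}|X(t_i)-\bar X_i|)$. By \eqref{eq:trunc}, the truncations contribute at most $C\Delta$ in $L^2$ altogether. Doob's and Gr\"onwall's inequalities give
\begin{equation}\label{eq:euler}
\E\|X-\bar X\|_T^2\le Ch.
\end{equation}

\emph{Step 2: from diffusions to chains.} The given scheme is also locally consistent with mesh $h'$ and tolerance $\theta+Ch^{1/2}$, after enlarging $K$. Apply Proposition \ref{prop:imit} with these parameters to $\bar X$. Since $h'\log^3(1/h')\le h\ell^4$, we obtain a controlled chain whose law is within $Cr_h$ of $\cL(\bar X)$. Together with \eqref{eq:euler} this bounds the first term.

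\emph{Step 3: from chains to diffusions.} Let $\bar q_j(x,u)$ be the law of $\Xi1_{\{|\Xi|\le h'\}}$, where $\Xi$ is Gaussian with mean $\Delta b(t_j,x,u)$ and covariance $\Delta\sigma(t_j,x,u)^2$. By Step 1, $\bar q$ is a locally consistent scheme with mesh $h'$ and tolerance $Ch^{1/2}$. A controlled chain for $q$ is a relaxed chain, with $m_j=\delta_{u_j}$. By Proposition \ref{prop:imit}, its law is within $Cr_h$ of the law of a controlled chain for $\bar q$.

The latter law can be realized on a space carrying a Brownian motion and independent uniform variables. Use the $j$-th uniform variable to draw $u_j$ from its conditional law given the earlier controls and steps, and use the Brownian increment to produce the step. The chain is then the process $\bar X$ of Step 1 for the control equal to $u_j$ on $[t_j,t_{j+1})$. Now \eqref{eq:euler} bounds the second term.\epf

\begin{corollary}\label{cor:value}
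For every controlled diffusion there is a controlled chain, and for every controlled chain there is a controlled diffusion, such that the two laws are within $Cr_h$ in $W_2$ and $|J-J^h|\le Cr_h$. In particular $|V-V^h|\le Cr_h$, and if $\theta\le Kh^{1/2}$, then
\[
|V-V^h|\le C\,h^{1/2}\log^2(1/h).
\]
\end{corollary}

\pf{Proof} Append to $X$ a coordinate that starts at $0$ and has drift $f$ and no noise. Append to the scheme the step $\Delta f(t_j,x,u)$. Assumption \ref{ass} and \eqref{eq:lc} are preserved, with a larger $K$. Both costs are now the expectation of the same Lipschitz function of the enlarged path. Apply Theorem \ref{thm:main} in dimension $d+1$.\epf

In the Markovian case $V$ is given by the viscosity solution of a possibly degenerate Bellman equation, and $V^h$ by an explicit monotone scheme. For such schemes the corollary closes, up to the logarithm, the gap between the exponents $1/5$ and $1/2$ in \cite{BJ}.

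\subsection{Approximating the solutions of the MFG}

For each $\nu\in\cM$ fix a scheme that is locally consistent with $(b_\nu,\sigma_\nu)$, with the same $h,\Delta,\theta,K$. Define \emph{$\eps$-solutions of the discrete MFG} as in Definition \ref{def:mfg}, using controlled chains, $J^h_\nu$, and $V^h_\nu$. The parameter $\eps$ accounts for stopping an iteration after finitely many rounds, and for any quadrature used to evaluate $g_\nu$.

\begin{theorem}\label{thm:mfg}
Let $T>0$ be arbitrary and let $\eps\ge0$.
\begin{enumerate}
\item[(a)] Every $\eps$-solution of the discrete MFG is an $(\eps+Cr_h)$-solution of the MFG. Every $\eps$-solution of the MFG is an $(\eps+Cr_h)$-solution of the discrete MFG.
\item[(b)] Suppose that only $g_\nu$ depends on $\nu$. If $\nu$ is a solution of the MFG and $\nu_h$ is an $\eps$-solution of the discrete MFG, then
\begin{equation}\label{eq:mono}
\int_{\cC}(g_\nu-g_{\nu_h})\,d(\nu-\nu_h)\le C\,(\eps+r_h).
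\end{equation}
\end{enumerate}
\end{theorem}

\pf{Proof} For (a), freeze the given $\eps$-solution in the coefficients and apply Corollary \ref{cor:value} to the process in its definition. The law, the cost, and the value each change by at most $Cr_h$.

For (b), put $\eps'=\eps+Cr_h$. Let $X$ be an optimally controlled diffusion for $J_\nu$ with law $\nu$. By (a) there is a controlled diffusion $X'$ that is $\eps'$-optimal for $J_{\nu_h}$ and whose law $\mu$ satisfies $W_1(\mu,\nu_h)\le\eps'$. Both are admissible in both problems. Add the inequalities $J_\nu(X)\le J_\nu(X')$ and $J_{\nu_h}(X')\le J_{\nu_h}(X)+\eps'$. The terms with $f$ cancel, leaving $\int(g_\nu-g_{\nu_h})\,d(\nu-\mu)\le\eps'$. Replacing $\mu$ by $\nu_h$ costs at most $2K\eps'$.\epf

\begin{remark}
Part (a) requires neither uniqueness nor monotonicity. In part (b), $g_\nu$ is a function of the whole path, so it may contain a running cost of interaction. The left side of \eqref{eq:mono} is the Lasry--Lions form, which is nonnegative for monotone games. For the queueing example in \cite[Section 3.1]{BBC}, in the notation used there, it equals
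\[
\int_0^Ta_3(t)\Big|\int a_4\,d(\nu(t)-\nu_h(t))\Big|^2dt+\Big|\int a_5\,d(\nu(T)-\nu_h(T))\Big|^2.
\]
When $a_3>0$, \eqref{eq:mono} thus bounds the error in the moments through which the servers interact, on any horizon and for any compact control set.
\end{remark}

\section{Proofs of the auxiliary results}\label{sec4}

\pf{Proof of Lemma \ref{lem:corr}} Write $\mathsf s=\mathsf s[q]$, $\vartheta=|\varsigma-\mathsf s|$, and $\xi^\circ=\xi-\E\xi$. Let $\Pi$ be the spectral projection of $\mathsf s$ onto the eigenvalues larger than $\vartheta$. Let $G$ be the inverse of $\mathsf s$ on the range of $\Pi$, extended by zero. With $\mathsf e$ a vector of independent symmetric signs, put
\[
\chi=\Delta\beta+\varsigma G\xi^\circ+\sqrt\Delta\,\varsigma(I-\Pi)\mathsf e.
\]
Since $\operatorname{Cov}(G\xi^\circ)=\Delta\Pi$, the covariance of $\chi$ is $\Delta\varsigma^2$. The matrix $\varsigma G=\Pi+(\varsigma-\mathsf s)G$ has norm at most $2$, so $|\chi|\le Ch$. Finally, the centered part of $\chi-\xi$ is
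\[
(\varsigma-\mathsf s)G\xi^\circ-(I-\Pi)\xi^\circ+\sqrt\Delta\,\varsigma(I-\Pi)\mathsf e.
\]
Each term has second moment at most $4d\Delta\vartheta^2$, because $|\mathsf s(I-\Pi)|\le\vartheta$ and $|\varsigma(I-\Pi)|\le2\vartheta$.\epf

\pf{Proof of Proposition \ref{prop:inv}} In this proof $C$ depends only on $c$ and $d$. It suffices to treat $j=n$. Put $s_j=j\tau$. On $[s_j,s_{j+1})$ let $a=a_j$, $A=A_j$, and $L=\frac12a:D^2$. Let $P_t$ be the transition kernel, from time $t$ to time $s_n$, of the diffusion with generator $L$. Let $R$ be the kernel of convolution with $\rho_\eta=\eta^{-d}\rho(\cdot/\eta)$. Define
\[
\Sigma(t)=\eta^2I+\int_t^{s_n}A\,ds,\qquad\kappa_j=1+\tr\big(\Sigma(s_{j+1})^{-1}A_j\big),
\]
and write $\kappa=\kappa_j$ on $[s_j,s_{j+1})$. Since $s_n\le1/\ell$,
\begin{equation}\label{eq:Sigma}
\eta^2I\le\Sigma\le(C/\ell)I,\qquad A\le\kappa\Sigma.
\end{equation}
The eigenvalues of $\tau\Sigma(s_{j+1})^{-1}A_j$ lie in $[0,c]$, and on this interval $x\le(1+c)\log(1+x)$. Therefore
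\begin{equation}\label{eq:logdet}
\tau\sum_{j<n}\kappa_j\le1+(1+c)\sum_{j<n}\log\frac{\det\Sigma(s_j)}{\det\Sigma(s_{j+1})}\le C\ell.
\end{equation}

\emph{Step 1: derivative estimates.} For a symmetric $p$-linear form $M$ and matrices $B_1,\dots,B_p\ge0$ put
\[
|M|^2_{B_1,\dots,B_p}=\sum_{i_1,\dots,i_p}M\big[B_1^{1/2}e_{i_1},\dots,B_p^{1/2}e_{i_p}\big]^2,
\]
where $\{e_i\}$ is the standard basis. This expression is symmetric in the $B_i$, and it is linear and nondecreasing in each of them. For symmetric matrices $B$ and $M$,
\begin{equation}\label{eq:BM}
-A\le B\le A\quad\Longrightarrow\quad|B:M|\le\sqrt d\,|M|_{A,A}.
\end{equation}

Fix $\psi\in\cC_b^\infty(\R^d)$, and let $\ph(t)=P_tR\psi$ and $v(t)=P_tR|D\psi|^2$. Both solve $(\partial_t+L)\phi=0$. On each $[s_j,s_{j+1}]$ they are smooth with bounded derivatives, since $a_j$ is smooth and uniformly positive definite. For $p=1,2,3$ define
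\[
E_p=|D^p\ph|^2_{I,\Sigma,\dots,\Sigma},\qquad F_p=|D^{p+1}\ph|^2_{I,\Sigma,\dots,\Sigma,A},
\]
with $p-1$ copies of $\Sigma$ in each. We claim that
\begin{equation}\label{eq:bern}
E_1+E_2+E_3\le Cv.
\end{equation}

Let $M_p=(\partial_t+L)D^p\ph$ and $F_0=0$. Since $\Sigma'=-A$ and $a\ge A/c$,
\begin{equation}\label{eq:boch}
(\partial_t+L)E_p\ge c^{-1}F_p-(p-1)F_{p-1}-2E_p^{1/2}\,|M_p|_{I,\Sigma,\dots,\Sigma}.
\end{equation}
Differentiating the equation for $\ph$ in directions $y_1,\dots,y_p$ gives
\[
M_p[y_1,\dots,y_p]=-\frac12\sum_{\emptyset\ne S\subset\{1,\dots,p\}}D^{|S|}a[y_S]:D^{p-|S|+2}\ph[y_{S^c},\cdot,\cdot].
\]
Take $y_1=e_{i_1}$ and $y_k=\Sigma^{1/2}e_{i_k}$ for $k\ge2$. By \eqref{eq:Sigma}, $|y_k|^2\le C/\ell$ for $k\ge2$. By \eqref{eq:rel} and \eqref{eq:BM}, the square of the term indexed by $S$ is at most
\[
C\prod_{k\in S}|y_k|^2\cdot\big|D^{p-|S|+2}\ph[y_{S^c},\cdot,\cdot]\big|^2_{A,A}.
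\]
If $1\in S$, bound one copy of $A$ by $cI$. The result is at most $CF_{p-|S|+1}$. If $1\notin S$, the product is at most $C/\ell$, and we bound one copy of $A$ by $\kappa\Sigma$. The result is at most $C(\kappa/\ell)F_{p-|S|+1}$. Hence
\[
|M_p|^2_{I,\Sigma,\dots,\Sigma}\le C(1+\kappa/\ell)\sum_{i\le p}F_i,
\]
and \eqref{eq:boch} with Young's inequality yields
\[
(\partial_t+L)E_p\ge\frac1{2c}F_p-C\sum_{i<p}F_i-C(1+\kappa/\ell)E_p.
\]
For a large constant $\Lambda$, the function $E=\Lambda^2E_1+\Lambda E_2+E_3$ therefore satisfies $(\partial_t+L)E\ge-C(1+\kappa/\ell)E$. By \eqref{eq:logdet}, $\int_0^{s_n}(1+\kappa/\ell)\,dt\le C$. It\^o's formula then gives $E(t)\le CP_tE(s_n)$. At time $s_n$ we have $\Sigma=\eta^2I$, and $|D^pR\psi|\le C\eta^{1-p}R|D\psi|$ by \eqref{eq:rho}. Thus $E(s_n)\le CR|D\psi|^2$, and \eqref{eq:bern} follows.

\emph{Step 2: replacing one step.} Fix $j<n$ and condition on $\cF_j$. Write $z=Z_j$ and $\zeta=\zeta_j$, and consider the laws
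\[
\mu=\cL(z+\zeta)\,R\,P_{s_{j+1}}R,\qquad\mu'=\delta_z\,R\,P_{s_j}R.
\]
We will show that
\begin{equation}\label{eq:onestep}
W_2(\mu,\mu')\le C\eta\tau\kappa_j.
\end{equation}
Let $\Phi=R\ph(s_{j+1})$ and $G^2=Rv(s_{j+1},z)$. For $|y|\le c\eta$, the ratio $Rv(s_{j+1},z+y)/G^2$ lies between $e^{-c}$ and $e^c$, by \eqref{eq:rho}. In particular
\begin{equation}\label{eq:G}
G^2\le C\mu(|D\psi|^2).
\end{equation}
Two integrations by parts and \eqref{eq:rho} give $|\partial_tRv|=|RLv|\le C\eta^{-2}Rv$. Since $\tau\le\eta^2$,
\begin{equation}\label{eq:Gt}
Rv(t,z)\le CG^2,\qquad t\in[s_j,s_{j+1}].
\end{equation}

We first expand $\mu(\psi)=\E_j\Phi(z+\zeta)$. By \eqref{eq:bern}, \eqref{eq:Sigma}, and Jensen's inequality, $|D\Phi(z)|\le CG$, $|D^2\Phi(z)|\le CG/\eta$, and
\[
\big|D^3\Phi(z+y)[\zeta,\zeta,\zeta]\big|\le CG\,|\zeta|\,\big|\Sigma(s_{j+1})^{-1/2}\zeta\big|^2,\qquad|y|\le c\eta.
\]
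By \eqref{eq:walk}, \eqref{eq:rel}, and $\Sigma\ge\eta^2I$, we have $\E_j|\Sigma(s_{j+1})^{-1/2}\zeta|^2\le C\tau\kappa_j$. Taylor's formula and \eqref{eq:walk} now give
\begin{equation}\label{eq:exp1}
\big|\mu(\psi)-\Phi(z)-\tfrac\tau2a_j(z):D^2\Phi(z)\big|\le C\eta\tau\kappa_jG.
\end{equation}

Next, $\mu'(\psi)=\Phi(z)+\int_{s_j}^{s_{j+1}}RL\ph(t,z)\,dt$. By \eqref{eq:bern} and \eqref{eq:Sigma},
\begin{equation}\label{eq:AA}
|D^2\ph|_{A,A}+|D^3\ph|_{I,A,A}\le C\kappa\sqrt v.
\end{equation}
Since $\pm(a_j(y)-a_j(z))\le C|y-z|A_j$, we obtain from \eqref{eq:BM}, the Cauchy--Schwarz inequality, and \eqref{eq:Gt} that
\[
\big|RL\ph(t,z)-\tfrac12a_j(z):D^2R\ph(t,z)\big|\le C\kappa_j\int\rho_\eta(y-z)\,|y-z|\sqrt{v(t,y)}\,dy\le C\eta\kappa_jG.
\]
Also $|DL\ph|\le C\kappa\sqrt v$, by \eqref{eq:rel}, \eqref{eq:BM}, and \eqref{eq:AA}. Placing one derivative on $\rho_\eta$,
\[
|\partial_tD^2R\ph(t,z)|=|D^2RL\ph(t,z)|\le C\eta^{-1}R|DL\ph|(t,z)\le C\eta^{-1}\kappa_jG.
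\]
As $\tau\le\eta^2$, it follows that $|D^2R\ph(t,z)-D^2\Phi(z)|\le C\eta\kappa_jG$ on $[s_j,s_{j+1}]$. Hence \eqref{eq:exp1} also holds with $\mu'$ in place of $\mu$. With \eqref{eq:G} we conclude that
\[
|\mu(\psi)-\mu'(\psi)|\le C\eta\tau\kappa_j\,\mu(|D\psi|^2)^{1/2},
\]
and Lemma \ref{lem:peyre} gives \eqref{eq:onestep}.

\emph{Step 3: summing the steps.} Let $\mu_j=\cL(Z_j)RP_{s_j}R$. The averages of $\mu$ and $\mu'$ over $\cF_j$ are $\mu_{j+1}$ and $\mu_j$. Since $W_2^2$ is jointly convex, $W_2(\mu_{j+1},\mu_j)\le C\eta\tau\kappa_j$. By \eqref{eq:logdet}, $W_2(\mu_n,\mu_0)\le C\eta\ell$. Moreover $\mu_n=\cL(Z_n)RR$, so $W_2(\cL(Z_n),\mu_n)\le C\eta$. The law $\mu_0$ is the same for $Z$ and $Z'$, and the triangle inequality completes the proof.\epf

\pf{Proof of Proposition \ref{prop:imit}}

\emph{Step 1: the marginal laws.} Given all the draws up to and including $u_j$, the step $\xi'_j$ has law $q_j(X',u_j)$. So $X'$ is a controlled chain.

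We show by induction that $H_k$ has its original law, and that $z_k$ has density $\rho$ and is independent of $H_k$. This is clear for $k=0$. Assume it for $k$, and fix $H_k=H$. If the reference walk starts with density $\rho$, then $Z_j$ has density $\E_H\rho(\cdot-S_j)$ for all $j_k\le j\le j_{k+1}$. Indeed, if this holds at $j$, then $Z_j$ and the record $\omega$ drawn at that step have joint law
\begin{equation}\label{eq:joint}
\rho(z-S_j(\omega))\,dz\,\PP_H(d\omega).
\end{equation}
Thus $Z_j-S_j(\omega)$ has density $\rho$ and is independent of $\omega$, and $Z_{j+1}$ is the sum of this variable and $S_{j+1}(\omega)$.

The conditional law of $y_k$ given $\cG_k$ is $Q_H(z_k,\cdot)$. Hence, given $H_k=H$ alone, $y_k$ has density $\E_H\rho(\cdot-S_{j_{k+1}})$. It follows that $y_k$ and the appended record have the joint law \eqref{eq:joint} with $j=j_{k+1}$. So the record has law $\PP_H$, and $z_{k+1}$ has density $\rho$ and is independent of it. This completes the induction. In particular $(m_j,\xi_j,\chi_j)_{j<N}$ has its original law. Since $\rho$ has exponential tails and there are at most $C\ell/h$ blocks, we also get
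\begin{equation}\label{eq:offset}
\E\max_k|z_k|^2\le C\ell^2.
\end{equation}

\emph{Step 2: oscillations within a block.} Each of the sequences $\xi,\chi,\xi'$ is bounded by $Ch$ and, in its own filtration, has conditional mean and second moment bounded by $C\Delta$. For any of them, let $\osc_k$ be the largest norm of a partial sum within block $k$. The conditional means contribute at most $C\delta\le C\eta$ to $\osc_k$. Put $p=d\ell/\eta$. Since $ph\le C$, each coordinate $\xi^\circ$ of a centered step satisfies $\E_je^{\pm p\xi^\circ}\le e^{Cp^2\Delta}$. Also $p^2\delta\le d^2\ell$. Doob's inequality gives, conditionally on the past at the beginning of the block,
\begin{equation}\label{eq:expm}
\E\,e^{\ell\osc_k/\eta}\le e^{C_1\ell},
\end{equation}
where $C_1$ depends only on $d,K,T$. A union bound over the blocks yields
\begin{equation}\label{eq:osc}
\E\max_k\osc_k^2\le Ch.
\end{equation}

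\emph{Step 3: the error in one block.} Condition on $\cG_k$ and write $H=H_k$. Put $M=2(C_1+1)$. By \eqref{eq:expm} for $\chi$, and since $\ell\ge2$,
\begin{equation}\label{eq:tail}
\E_He^{|S_j|}\le e^{C_1},\qquad\E_H\big[e^{|S_j|}1_{\{|S_j|>M\}}\big]\le e^{-(\ell-1)M+C_1\ell}\le h.
\end{equation}
By \eqref{eq:rho} and Jensen's inequality, $\E_H\rho(z-S_j)/\rho(z)$ lies between $e^{-C_1}$ and $e^{C_1}$. Therefore
\begin{equation}\label{eq:w}
C^{-1}e^{-|S_j|}\le w_j(z,\cdot)\le Ce^{|S_j|},\qquad|\partial_z^\gamma w_j|\le C_\gamma w_j.
\end{equation}
Define
\begin{gather*}
b_j(z)=\E_H\big[w_j(z,\cdot)\,\beta_k(m_j)\big],\qquad a_j(z)=\E_H\big[w_j(z,\cdot)\,\varsigma_k(m_j)^2\big]+hI,\\
A_j=\E_H\big[\varsigma_k(m_j)^2\big]+hI.
\end{gather*}
Split the expectations according to whether $|S_j|\le M$. Then \eqref{eq:tail} and \eqref{eq:w} give $C^{-1}A_j\le a_j(z)\le CA_j$. The derivative bound in \eqref{eq:w} gives $\pm\partial^\gamma a_j\le C_\gamma a_j$ and $|Db_j|\le C$. Thus \eqref{eq:rel} holds.

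We claim that for both the reference walk $Z$ and the walk $Z'$, the step $\zeta$ taken from position $z$ at index $j$ satisfies, conditionally on the past of the walk,
\begin{equation}\label{eq:moments}
\E\zeta=\frac\Delta\eta\,b_j(z),\qquad\E[\zeta\zeta^\top]=\frac\Delta h\,(a_j(z)-hI)+O(\Delta^2/h).
\end{equation}
For $Z$, note that $w_j(z,\omega)$ depends only on the triples before $j$. Given these and $m_j$, the variable $\chi_j$ has mean $\Delta\beta_k(m_j)$ and covariance $\Delta\varsigma_k(m_j)^2$ under $\PP_H$. This gives \eqref{eq:moments}. For $Z'$, given all the draws up to $u_j$, the variable $\chi'_j$ has mean $\Delta\beta_k(u_j)$ and covariance $\Delta\varsigma_k(u_j)^2$. Averaging over $u_j$ and then over $\omega$ gives \eqref{eq:moments} again.

Both walks have steps bounded by $Ch/\eta=C\eta$. So they satisfy \eqref{eq:walk} with $\tau=\Delta/h$, and we have $\tau\le\eta^2$ and $n\tau\le1/\ell$. When both start at $z_k$, Proposition \ref{prop:inv} shows that their laws are within $C\eta\ell$ in $W_2$ at every index of the block. Put $D_k=\eta(y'_k-y_k)$, which is $\cG_{k+1}$-measurable. Then
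\begin{equation}\label{eq:D2}
\E\big[|D_k|^2\mid\cG_k\big]\le Ch^2\ell^2.
\end{equation}
The conditional mean is much smaller. By \eqref{eq:moments} and the Lipschitz property of $b_j$,
\begin{equation}\label{eq:D1}
\big|\E[D_k\mid\cG_k]\big|=\Delta\Big|\sum_{j=j_k}^{j_{k+1}-1}\big(\E[b_j(Z'_j)\mid\cG_k]-\E[b_j(Z_j)\mid\cG_k]\big)\Big|\le C\delta\eta\ell.
\end{equation}

\emph{Step 4: summing the blocks.} By construction,
\[
\sum_{j=j_k}^{j_{k+1}-1}\chi'_j=\eta(y'_k-z_k),\qquad\sum_{j=j_k}^{j_{k+1}-1}\chi_j=\eta(y_k-z_{k+1}).
\]
The offsets telescope, and so
\[
\sum_{j<j_k}(\chi'_j-\chi_j)=\eta(z_k-z_0)+\sum_{i<k}D_i.
\]
Apply Doob's inequality to the martingale part of the last sum. By \eqref{eq:offset}, \eqref{eq:D2}, and \eqref{eq:D1},
\begin{equation}\label{eq:core}
\E\max_k\Big|\sum_{j<j_k}(\chi'_j-\chi_j)\Big|^2\le Ch\ell^2+C\,\frac\ell h\,h^2\ell^2\le Ch\ell^3.
\end{equation}

It remains to undo the corrections. For $j$ in block $k$, the pair $(\mathsf b,\mathsf s)$ of the conditional law of $\xi_j$ differs from $(\beta_k(m_j),\varsigma_k(m_j))$ by at most $\theta+C(\sqrt\delta+\osc_k(\xi))$. Lemma \ref{lem:corr}, Doob's inequality, and \eqref{eq:osc} give
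\begin{equation}\label{eq:undo}
\E\max_k\Big|\sum_{j<j_k}(\chi_j-\xi_j)\Big|^2\le C(\theta^2+h).
\end{equation}
This is proved on the original space, and it holds on the new one by Step 1. For $\xi'_j$ the corresponding difference is at most
\[
\theta+C\big(\sqrt\delta+\osc_k(\xi')+\|X'-X\|_{t_{j_k}}\big).
\]
With $\alpha_k=\E\|X'-X\|^2_{t_{j_k}}$, the same argument on the new space gives
\[
\E\max_{i\le k}\Big|\sum_{j<j_i}(\chi'_j-\xi'_j)\Big|^2\le C(\theta^2+h)+C\delta\sum_{i<k}\alpha_i.
\]
Combine this with \eqref{eq:core} and \eqref{eq:undo}, and use \eqref{eq:osc} for the times inside the blocks. We obtain
\[
\alpha_k\le C(\theta^2+h\ell^3)+C\delta\sum_{i<k}\alpha_i.
\]
Gr\"onwall's inequality completes the proof.\epf

\section{Two examples}\label{sec5}

In both examples $T=1$, $x_0=0$, $\sigma=0$, and $f=0$.

\medskip\noindent{\bf The exponent in Theorem \ref{thm:main} and Corollary \ref{cor:value}.} This is the classical effect of numerical viscosity. Let $d=1$, $b=1$, and $g(x)=|x(1)-1|$, so that $V=0$. Consider any scheme with steps in $h\mathbb Z$, mean exactly $\Delta$, and $\theta\le Kh^{1/2}$. The upwind chain of \cite{KD}, which moves by $h$ with probability $\Delta/h$, is one such scheme.

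Since $\xi_j^2\ge h|\xi_j|$, the conditional variance of a step is at least $h\Delta-\Delta^2\ge h\Delta/2$. It is at most $\theta^2\Delta$. Thus $M=X_N-1$ satisfies $\E M^2\ge h/2$, and $\E M^4\le Ch^2$ by Rosenthal's inequality for martingales. H\"older's inequality gives
\[
V^h\ge\inf\frac{(\E M^2)^{3/2}}{(\E M^4)^{1/2}}\ge\frac{h^{1/2}}{C}.
\]
So no lattice scheme of this kind converges faster than $h^{1/2}$, either in value or in law.

\medskip\noindent{\bf The exponent in \eqref{eq:mono}.} Let $d=3$, $U=\{0,1\}$, and $b=(\gamma u,u,u)$, where $\gamma\in(0,1]$ is chosen below. Write $\bar\nu=\int x_1(1)\,d\nu$, let $\cM$ consist of the laws with finite first moment and $\bar\nu\in[0,1]$, and put
\[
g_\nu(x)=\bar\nu\,x_1(1)-|x_2(1)-x_3(1)|.
\]
The game is monotone, and the left side of \eqref{eq:mono} is $(\bar\nu-\bar\nu_h)^2$. In continuous time the last two coordinates coincide, and if $\bar\nu>0$ the only optimal control is $u=0$. Hence the unique solution has $\bar\nu=0$.

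Take $\Delta=h^2$ and move each coordinate independently by the upwind rule, so that $\theta=h^{1/2}$. The discrete MFG has a solution $\nu_h$ by Kakutani's theorem. Let $\bar u=\Delta\,\E\sum_ju_j$ for its control, so that $\bar\nu_h=\gamma\bar u$. The difference of the last two coordinates at time $1$ has second moment at most $2h\bar u$. The equilibrium cost is therefore at least $-(2h\bar u)^{1/2}$.

Under the control $u\equiv1$, the argument of the first example shows that this difference has mean absolute value at least $c_0h^{1/2}$, with an absolute constant $c_0\in(0,1]$. So that control costs at most $\gamma^2-c_0h^{1/2}$. Choose $\gamma^2=c_0h^{1/2}/2$. Optimality forces $\bar u\ge c_0^2/8$, and hence $(\bar\nu-\bar\nu_h)^2\ge h^{1/2}/C$. The constant $K$ does not depend on $h$, so \eqref{eq:mono} is optimal over the class, up to the logarithm.

\medskip
Two questions remain. We do not know whether the logarithmic factor in Theorem \ref{thm:main} can be removed. We also do not know the best exponent in the smaller class of schemes that match the first two moments exactly, to which these examples do not apply.

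\end{document}
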